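# Sharp thresholds for Procrustes matching in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two clouds of $n$ Gaussian points in $\mathbb R^d$ are $\rho$-correlated after an unknown permutation and an unknown orthogonal transformation. Sharp thresholds for recovering the permutation were known for $d=o(\log n)$. In high dimension, the best bounds lost unspecified constants. We determine the sharp thresholds for exact and almost exact recovery for every sequence $d=d(n)$. Below the almost exact threshold, no positive fraction of the points can be matched. The thresholds change form at $d\asymp\sqrt{n\log n}$, where they are given by an explicit integral. In the proof we trap the permutation in a candidate set, using artificial noise as in Ota and Imaizumi, and then compare only candidates.

## 1. Introduction

Let $x_i,z_i$, $i\in[n]$, be independent $N(0,I_d)$ vectors. Independently, let $\pi^*$ be a uniform permutation of $[n]$ and let $Q$ be Haar distributed on the orthogonal group $\mathbb O_d$. We observe the $n\times d$ matrices $X,Y$ with rows $x_i,y_i$, where
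$$y_{\pi^*(i)}=\rho\,Q^\top x_i+\sqrt{1-\rho^2}\,z_i .$$
The parameters $d=d(n)$ and $\rho=\rho(n)\in(0,1)$ are known. *Procrustes matching* is the problem of recovering $\pi^*$. It is equivalent to matching the weighted graphs $XX^\top$ and $YY^\top$ [WWXY].

The *overlap* of an estimator is the fraction of indices on which it agrees with $\pi^*$. Recovery is *exact* if the overlap is $1$ with high probability (w.h.p.). It is *almost exact* if the overlap tends to $1$ in probability.

### Previous results

- For $d=o(\log n)$, Wang, Wu, Xu and Yolou [WWXY] located the exact and almost exact thresholds at $1-\rho^2=n^{-4/d}$ and $1-\rho^2=n^{-2/d}$.
- For $d\gg\log n$ and $d\log d\ll n$, Even, Ganassali, Maier and Massoulié [EGMM] proved almost exact recovery when $\rho\to1$.
- The best high-dimensional result is due to Niu, Schramm and Xu [NSX]. For $d\ge\operatorname{polylog}n$, exact recovery is possible when $\rho^2\gtrsim\max\{\log n/d,\sqrt{\log n/n}\}$. This matches the lower bound of [WWXY] up to a constant when $d\ll\sqrt{n\log n}$.

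Sharp results exist for two simpler models: known $Q$ [DCK, KN, MV1], and Gaussian graphs with independent edges [Ga, WXY]. That an unknown rotation changes the thresholds is also noted in [MV2]. A threshold up to constants for a spherical model with binary edges is announced in [HJLL].

### New results

For $s>0$ and $|\xi|<1$, put $r=1/(1-\xi^2)$ and $R=r-(r-2s)^2$. Define
$$w_s(\xi)=\frac{(2r^2-r-s)\sqrt{R_+}}{2\pi s},\qquad q(s)=\int_{-1}^1\xi^2w_s(\xi)\,d\xi,\qquad \bar q(s)=\frac1s\int_0^sq .$$
We show that $q$ is increasing and concave, with $q(s)\sim s$ at $0$ and $q(\infty)=1$. Now set
$$\gamma=\log\frac1{1-\rho^2},\qquad s=\frac{n\gamma}d,\qquad A=\frac{d\gamma\,\bar q(s)}{2\log n},\qquad B=\frac{d\gamma\,q(s)}{4\log n}.$$
The properties of $q$ give $B\le A\le2B$.

**Theorem 1.** Let $d(n)$ and $\rho(n)$ be arbitrary.

(a) If $\liminf B>1$, the maximum likelihood estimator recovers $\pi^*$ exactly. If $\limsup B<1$, every estimator equals $\pi^*$ with probability $o(1)$.

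(b) If $\liminf A>1$, almost exact recovery is possible. If $\limsup A<1$, the overlap of every estimator tends to $0$ in probability.

The thresholds are therefore as follows, up to a factor $1+o(1)$ in $\gamma$.

| Dimension | Almost exact | Exact |
|---|---|---|
| $d\ll\sqrt{n\log n}$ | $\gamma=2\log n/d$ | $\gamma=4\log n/d$ |
| $d\sim c\sqrt{n\log n}$ | $\int_0^sq=2/c^2$ | $s\,q(s)=4/c^2$ |
| $d\gg\sqrt{n\log n}$ | $\rho^4=4\log n/n$ | $\rho^4=4\log n/n$ |

We also find the exponent of the smallest confidence set for $\pi^*$. Let $Y^\pi$ have rows $y_{\pi(i)}$, and let $\Lambda_\pi=\Lambda(X,Y^\pi)$ be the likelihood of $\pi$ with $Q$ integrated out, defined in (1) below. Draw $L$ artificial pairs $(X^{(\ell)},Z^{(\ell)})$ of independent standard Gaussian $n\times d$ matrices. The *candidate set* is
$$\mathcal C=\{\pi:\Lambda_\pi\ge\tau\},\qquad \tau=\min_{\ell\le L}\Lambda\big(X^{(\ell)},\ \rho X^{(\ell)}+\sqrt{1-\rho^2}\,Z^{(\ell)}\big).$$

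**Theorem 2.** For all $n,d,\rho,L$ and all fixed $\pi^*,Q$, we have $\mathbb P(\pi^*\notin\mathcal C)\le1/(L+1)$. If $L$ is fixed and $A\to a\in(0,\infty)$, then:

(a) W.h.p., $|\mathcal C|\le n^{(1-a)_+n+o(n)}$.

(b) If $a>1$, then w.h.p. all members of $\mathcal C$ have overlap $1-o(1)$.

(c) For every $\varepsilon>0$ and every data-dependent set $\mathcal D$, we have $\mathbb P(\pi^*\in\mathcal D,\ |\mathcal D|\le n^{(1-a-\varepsilon)n})\to0$.

These results are information-theoretic. We make no claim about running time or about the boundary cases $A\to1$ and $B\to1$.

### Method

Ota and Imaizumi [OI] study sparsely permuted regression, where a permutation is also entangled with a continuous nuisance parameter. They use artificial noise, the *repro samples* of [XW], to build a candidate set with miscoverage $O(1/L)$. They then work uniformly over that set. They identify the nuisance parameter from the rows on which two nearby permutations agree.

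We borrow their use of artificial noise, but build the set by thresholding a pivot instead of collecting minimizers. Theorem 2(b) shows that any two candidates differ on few rows, so sparsity is a conclusion here and not an assumption. We then estimate $Q$ from the rows on which two candidates agree, and use the other rows to decide between them.

## 2. Preliminaries

**Notation.** We write $\|\cdot\|$ for the Euclidean or Frobenius norm, and $X_S$ for the rows of $X$ indexed by $S$. Put $\sigma^2=1-\rho^2$, $\theta=\rho/\sigma^2$ and $\lambda=\rho^2/\sigma^2$, so that $1+\lambda=e^\gamma$.

Let $\mathbb E_U$ denote Haar expectation. Put $F(M)=\log\mathbb E_Ue^{\langle M,U\rangle}$. Let $\mu_M$ be the law with Haar density $e^{\langle M,U\rangle-F(M)}$, and let $\bar U(M)=\nabla F(M)$ be its mean.

The function $F$ is nonnegative, convex, $\sqrt d$-Lipschitz, and invariant under left and right orthogonal multiplication. So if $M=\sum m_iu_iv_i^\top$ is a singular value decomposition, then $\bar U(M)=\sum\xi_iu_iv_i^\top$. Here $\xi_i\in[0,1]$ is a nondecreasing function of $m_i$ that vanishes when $m_i=0$.

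The density of $N(\rho x,\sigma^2I)$ with respect to $N(0,I)$ is
$$K(x,y)=\sigma^{-d}\exp\{\theta\langle x,y\rangle-\tfrac\lambda2(\|x\|^2+\|y\|^2)\}.$$
For $k\times d$ matrices, put $K_U(X,Y)=\prod_iK(U^\top x_i,y_i)$ and
$$\Lambda(X,Y)=\mathbb E_UK_U(X,Y)=\sigma^{-kd}\exp\{F(\theta X^\top Y)-\tfrac\lambda2(\|X\|^2+\|Y\|^2)\}.\tag1$$
Then $\Lambda_\pi$ is the density of the data given $\pi^*=\pi$, relative to independent Gaussian $X,Y$. Its maximizer maximizes the probability of exact recovery.

Given correctly matched rows, the posterior of $Q$ is $\mu_{\theta X^\top Y}$. We often use the *Nishimori identity*: given the data, $Q$ is exchangeable with independent posterior draws.

By invariance, we take $\pi^*=\mathrm{id}$ and $Q=I$ when computing probabilities, so that $Y=\rho X+\sigma Z$. We abbreviate $\Lambda(S)=\Lambda(X_S,Y_S)$ and $K_U(S)=K_U(X_S,Y_S)$.

**Standard tools.** We use Gaussian concentration, the Hanson–Wright inequality, and the usual bounds on extreme singular values of Gaussian matrices [Ve]. We also use the following facts.

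- **(T1)** For a smooth function $f$ of a standard Gaussian vector and $p\ge2$, we have $\|f-\mathbb Ef\|_{L^p}\le C\sqrt p\,\|\nabla f\|_{L^p}$ [Pi].
- **(T2)** On each component of $\mathbb O_d$, $d\ge3$, a $1$-Lipschitz function is sub-Gaussian about its mean, with variance proxy $C/d$ [Me].
- **(T3)** If $d\ge4j$, then $\mathbb E_U(\operatorname{tr}U^j)^2\le j+1$ [DE].
- **(T4)** If $d>2k+1$, the top left $k\times k$ block $W$ of $U$ has density proportional to $\det(I-WW^\top)^{(d-2k-1)/2}$ on $\{\|W\|_{\rm op}<1\}$ [Me]. This density is $(d-2k-1)$-strongly log-concave. By the Brascamp–Lieb inequality, each entry has variance at most $1/(d-2k-1)$ under any tilt by $e^{\langle M,W\rangle}$.

Finally, let $y=\rho x+\sigma z$ with $x,z$ independent standard Gaussian vectors of any dimension. If $\rho\to0$ and $\|H\|_{\rm op}\to0$, then
$$\log\mathbb Ee^{x^\top Hy}=-\tfrac12\log\det\big(I-\rho(H+H^\top)-\sigma^2HH^\top\big)=\rho\operatorname{tr}H+(\tfrac12+o(1))\|H\|^2.\tag2$$

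**Reduction to three regimes.** Adding independent noise to $Y$ and rescaling lowers $\rho$, so optimal performance is monotone in $\rho$. Both $A$ and $B$ increase continuously from $0$ to $\infty$ with $\rho$. It also suffices to prove each claim along a further subsequence of any subsequence.

We may therefore assume that $A\to a$ and $B\to b$ with $0<b\le a<\infty$, and that one of the following holds.

- **(L)** $s\to\infty$. Then $d\gamma\sim2a\log n=4b\log n$ and $d^2=o(n\log n)$.
- **(C)** $s\to s_0\in(0,\infty)$. Then $d\asymp\sqrt{n\log n}$ and $\rho^2d\asymp\log n$.
- **(H)** $s\to0$. Then $a=b$, $d\gg\sqrt{n\log n}$ and $\rho^2d\to\infty$.

In (C) and (H), we have $\rho^4\asymp\log n/n$, $\theta\sim\rho$ and $\lambda\sim\gamma\sim\rho^2$. We may also assume that $d/n$ converges in $[0,\infty]$, and that $d\le n^{1/4}$ holds either always or never.

## 3. Estimating an orthogonal matrix

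Let $G$ be a standard Gaussian $d\times d$ matrix, and let $N=\sqrt s\,Q+G/\sqrt d$ with $Q$ Haar. The posterior of $Q$ given $N$ is $\mu_{d\sqrt sN}$. Put $q_d(s)=d^{-1}\mathbb E\|\mathbb E[Q\mid N]\|^2$. Denoising problems of this type are studied in [TEKMZ, PM]. We need an explicit limit and its concavity, so we give a direct proof.

**Lemma 3.** The function $q$ is continuous, increasing and concave, with $q(s)\sim s$ at $0$ and $q(\infty)=1$. For fixed $s\ne1$, $q_d(s)\to q(s)$ as $d\to\infty$.

*Proof. Step 1: the spectrum.* By [DS], the symmetrized empirical distribution of the singular values of $N$ converges to the law $\nu_s$ whose Cauchy transform satisfies $g(z)=\omega/(\omega^2-s)$, where $\omega=z-g(z)$. This law is the free convolution of $\nu=\frac12(\delta_{\sqrt s}+\delta_{-\sqrt s})$ with the standard semicircle law.

Biane [Bi] describes it as follows. For $u\in\mathbb R$, let $v$ be the positive solution of $\int\frac{\nu(dt)}{(u-t)^2+v^2}=1$, or $0$ if there is none. Then $x=u+\int\frac{(u-t)\nu(dt)}{(u-t)^2+v^2}$ is an increasing homeomorphism in $u$, and $\nu_s$ has density $v/\pi$ at $x$.

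With $r=u^2+v^2+s$, the equation for $v$ reads $r^2-4su^2=r$. So $\xi=2u\sqrt s/r$ satisfies $r=1/(1-\xi^2)$, and
$$v^2=\frac R{4s},\qquad x=x_s(\xi)=\frac{\xi(r-s)}{\sqrt s},\qquad\partial_\xi x_s=\frac{2r^2-r-s}{\sqrt s}.$$
Hence $w_s$ is a probability density, and its image under the increasing map $x_s$ on $\{R>0\}$ is $\nu_s$. On this set $r+\sqrt r>2s$, which gives $q(\infty)=1$.

*Step 2: a continuity equation.* Put $p=1-\xi^2$ and $P(p)=p^2R=p-(1-2sp)^2$. For $s\ne1$ the zeros of $P$ as a function of $\xi$ are simple, which justifies the differentiations below. All integrals are over $\{P>0\}$.

Let $j_s=\xi(2s+r)\sqrt R/(4\pi s^2)$. Then
$$\partial_sw_s+\partial_\xi j_s=0.\tag3$$
Indeed, $\xi\,\partial_\xi r=2r(r-1)$, so $4\pi s^2\sqrt R$ times the left side equals
$$R(2s+r-2r^2)+4s(2r^2-r-s)(r-2s)+(2s+r)r(r-1)(1-2r+4s),$$
which expands to zero.

*Step 3: concavity.* By (3), $s^2q'(s)=\frac1{2\pi}\int\xi^2(2s+r)\sqrt R\,d\xi$. Differentiating and integrating by parts gives
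$$(s^2q')'=\frac1\pi\int\frac{\xi^2P'(p)}{\sqrt P}\,d\xi=\frac1\pi\int\sqrt P\,d\xi=:h(s).$$
Direct computation gives
$$h-sh'=\frac1\pi\int\frac{(1+2s)p-1}{\sqrt P}\,d\xi,\qquad \partial_\xi(\xi\sqrt P)=\frac{2(1+2s)[(1+2s)p-1]-12s^2p^2}{\sqrt P}.$$
The second expression integrates to zero, so $h-sh'\ge0$. The integrals defining $q$, $s^2q'$ and $h$ are continuous at $s=1$. Thus $h(s)/s$ is nonincreasing on $(0,\infty)$.

Since $P=4sp(1-sp)-\xi^2$, as $s\to0$ we have $q\to0$, $s^2q'\to0$ and $h\sim2s$. Therefore
$$q'(s)=\int_0^1t\,\frac{h(st)}{st}\,dt$$
is positive and nonincreasing, and $q'(0+)=1$.

*Step 4: convergence.* Write $N=\sum\varsigma_iu_iv_i^\top$ and $\mathbb E[Q\mid N]=\sum\xi_iu_iv_i^\top$. Let $f$ be an even polynomial. Then $d^{-1}\sum f(\varsigma_i)$ is a polynomial of bounded degree in $\sqrt s$. For each $s$ it converges in $L^1$ to $\int f\,d\nu_s$, since $\|N\|_{\rm op}$ has bounded moments.

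By polynomial interpolation, its derivative in $\sqrt s$ also converges in $L^1$. That derivative is $d^{-1}\sum f'(\varsigma_i)u_i^\top Qv_i$. Condition on $N$, and use (3) together with $w_s\partial_sx_s+j_s\partial_\xi x_s=\xi w_s/(2\sqrt s)$. We obtain, in $L^1$,
$$\frac1d\sum_if'(\varsigma_i)\xi_i\to\int f'(x_s(\xi))\,\xi\,w_s(\xi)\,d\xi.\tag4$$

Pass to a subsequence on which (4) and the spectral convergence hold almost surely for all even monomials. Write $\xi_i=g_d(\varsigma_i)$, with $g_d:\mathbb R\to[-1,1]$ odd and nondecreasing. By Helly's theorem, every subsequence of $(g_d)$ has a pointwise limit point $g$.

By monotonicity, $g_d(x_d)\to g(x)$ whenever $x_d\to x$ and $g$ is continuous at $x$. Since $\nu_s$ is symmetric, atomless and compactly supported, (4) forces $g(x_s(\xi))=\xi$ for $w_s$-almost every $\xi$. Thus $d^{-1}\sum\xi_i^2\to q(s)$, and bounded convergence finishes the proof. ∎

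We next upgrade this to exponential concentration in the matching model.

**Lemma 4.** In regime (C), after passing to a subsequence, the following holds uniformly over $k=(1-o(1))n$. Let $M=\theta X_{[k]}^\top Y_{[k]}$, and let $U,U'$ be independent draws from $\mu_M$. For each $\eta>0$ there is $c>0$ such that, for large $n$, with probability at least $1-e^{-cn}$, each of
$$\langle Q,U\rangle,\qquad\langle U,U'\rangle,\qquad\langle Q,\bar U(M)\rangle,\qquad\|\bar U(M)\|^2$$
is within $\eta d$ of $q(s_0)d$.

*Proof.* The functions $\varphi_d(\alpha,\beta)=d^{-2}\mathbb EF(\alpha dI+\beta\sqrt d\,G)$ are convex and uniformly Lipschitz. Pass to a subsequence on which they converge locally uniformly, to $\varphi$. We claim that $\varphi$ is differentiable at every point $(t,\sqrt t)$, $t>0$, with $\partial_\alpha\varphi=q(t)$.

Gaussian integration by parts and the Nishimori identity give $\frac{d}{dt}\varphi_d(t,\sqrt t)=(1+q_d(t))/2$. By Lemma 3, $\varphi(t,\sqrt t)=\frac12\int_0^t(1+q)$. So every subgradient $(g_1,g_2)$ at $(t,\sqrt t)$ satisfies
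$$g_1+\frac{g_2}{2\sqrt t}=\frac{1+q(t)}2 .$$

Put $M_t=tdI+\sqrt{td}\,G$. Jensen's inequality and the Nishimori identity give, for every real $\epsilon$,
$$\mathbb E[F((1+\epsilon)M_t)-F(M_t)]\le\log\mathbb Ee^{\epsilon\operatorname{tr}M_t}=td^2(\epsilon+\epsilon^2/2).$$
Hence $tg_1+\sqrt t\,g_2=t$. The two equations have a unique solution, and it has $g_1=q(t)$. This proves the claim.

Now write $\Sigma=X_{[k]}^\top X_{[k]}$. Then $M=\lambda\Sigma+\sqrt\lambda\,\Sigma^{1/2}G$ for a standard Gaussian $G$. Fix $\epsilon>0$ and $u>0$. With probability at least $1-e^{-cn}$, we have $\|\Sigma/n-I\|_{\rm op}\le\epsilon$ and $\|G\|\le2d$. On this event $\|M-M_{s_0}\|\le C\epsilon d^{3/2}$.

Combine this with Gaussian concentration for $F$ and with $d^2\gg n$. With probability at least $1-e^{-cn}$,
$$|d^{-2}F(M+u'dI)-\varphi(s_0+u',\sqrt{s_0})|\le C\epsilon\qquad\text{for }u'\in\{0,\pm u\}.$$
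Note that $F(M+u'dI)-F(M)=\log\mathbb E_{\mu_M}e^{u'd\operatorname{tr}U}$. Choose $u$ small and then $\epsilon$ small. The claim and Chernoff's bound give
$$\mu_M\big(|\operatorname{tr}U-q(s_0)d|>\eta d\big)\le2e^{-u\eta d^2/2}.$$

This treats $\langle Q,U\rangle$, and $\langle U,U'\rangle$ has the same law. The other two quantities are conditional means of these variables, which are bounded by $d$. Markov's inequality treats them. ∎

## 4. The likelihood of correctly matched rows

For $k\le n$ matched rows and $M=\theta X^\top Y$, (1) gives
$$\nabla_Y\log\Lambda=\theta X\bar U(M)-\lambda Y.\tag5$$
For large $d$ the two terms nearly cancel. The next lemma controls the difference.

**Lemma 5.** In (C) and (H), $\|\nabla_Y\log\Lambda\|_{L^n}\le C\rho^2n$ for all $k\le n$. In (H), for $k=n$, we have $\mathbb E\|\nabla_Y\log\Lambda\|^2\sim\rho^4n^2$. Both statements hold uniformly when $\rho$ is decreased.

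*Proof.* We use only that $\rho\to0$, that $d\ge\sqrt n$, and that $\kappa=\rho^2(n+d)/d$ is bounded, with $\kappa\to0$ in (H). This gives the last statement.

In this proof, $\lesssim$ denotes a bound in $L^p$ for $p=O(n)$. We have
$$\|X\|_{\rm op}\lesssim\sqrt{n+d},\qquad\|X\|,\|Y\|\lesssim\sqrt{nd},\qquad\|X^\top Y\|\lesssim d\sqrt n.\tag6$$
For the last bound, note that $\rho\|X^\top X\|\le\rho\|X\|_{\rm op}\|X\|\lesssim\sqrt\kappa\,d\sqrt n$. Also, given $X$,
$$\|X^\top Z\|\le\sqrt d\,\|X\|+t\|X\|_{\rm op}\quad\text{with probability at least }1-e^{-t^2/2}.\tag7$$

Suppose that $\|\bar U-\sigma^2M/d\|\le\epsilon_*\|M\|/d$ for a random $\epsilon_*$. Since $\theta^2\sigma^2=\lambda$, (5) gives
$$\big\|\nabla_Y\log\Lambda-\lambda(XX^\top/d-I)Y\big\|\le\epsilon_*\,\theta^2\|X\|_{\rm op}\|X^\top Y\|/d.\tag8$$
The factor multiplying $\epsilon_*$ is $\lesssim\rho^2\sqrt{n(n+d)}$.

To find $\epsilon_*$, use bases in which $M=\operatorname{diag}(m_i)$. Integration by parts along the rotation of columns $i\ne j$ gives
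$$\xi_i=m_i\,\mathbb E_{\mu_M}U_{ij}^2-m_j\,\mathbb E_{\mu_M}U_{ij}U_{ji}.\tag9$$

*Case $d=O(n)$.* Summing (9) over $j\neq i$ gives
$$(d-1)\bar U=M-\mathbb E_{\mu_M}[UM^\top U].$$
Off-diagonal entries vanish on both sides, by conjugation with diagonal sign matrices. Thus $\|\bar U\|\le2\|M\|/(d-1)$. With (5) and (6), this proves the $L^n$ bound.

The relative entropy of $\mu_M$ with respect to Haar measure is at most $\langle M,\bar U\rangle\le2\|M\|^2/(d-1)$. For $\|T\|=1$, the function $\langle T,UM^\top U\rangle$ is $2\|M\|_{\rm op}$-Lipschitz. Its mean on each component of $\mathbb O_d$ is $\langle T,M\rangle/d$. By (T2) and the Donsker–Varadhan inequality,
$$\|\mathbb E_{\mu_M}UM^\top U\|\le C(1+\|M\|_{\rm op})\|M\|/d .$$
So we may take $\epsilon_*=C\rho^2+C(1+\|M\|_{\rm op})/d$.

Since $X^\top Z$ has the law of $(X^\top X)^{1/2}G$, the $L^4$ norm of $\|M\|_{\rm op}/d$ is $O(\kappa+\sqrt\kappa)$. In (H), the right side of (8) is therefore $o(\rho^2n)$ in $L^2$.

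*Case $d/n\to\infty$.* Here $m_j=0$ for $j>k$. For $i\le k$ put $\psi_i=d\xi_i/m_i$. Summing (9) over $j>k$ gives
$$(1-k/d)\psi_i=1-\xi_i^2-\sum_{j\le k}\operatorname{Var}_{\mu_M}U_{ij}.$$
By (T4), $\psi_i=1-\xi_i^2+e_i$ with $|e_i|\le Cn/d$.

Let $\zeta=\|XX^\top/d-I\|_{\rm op}+\|YY^\top/d-I\|_{\rm op}$. Then $\zeta\lesssim\sqrt{n/d}$ and $|m_i/d-\theta|\le\theta\zeta$. Using $\xi_i=\psi_im_i/d$ and $\rho=\theta(1-\rho^2)$, we get
$$(\xi_i-\rho)\big(1+\theta(\xi_i+\rho)\big)=(m_i/d-\theta)\psi_i+\theta e_i .$$
Hence $|\xi_i-\rho|\le C\rho(\zeta+n/d)$, and we may take
$$\epsilon_*=\max_i|\psi_i-\sigma^2|\le C\rho^2\zeta(1+\zeta)+Cn/d .$$
This is $o(\sqrt{n/d})$ in $L^{2n}$, so the right side of (8) is $o(\rho^2n)$ in $L^n$. Since $\lambda\zeta\|Y\|\lesssim\rho^2n$, the $L^n$ bound follows.

In both cases, for $k=n$,
$$\mathbb E\|(XX^\top/d-I)Y\|^2=\sigma^2n(n+1)+\rho^2\,\mathbb E\|(XX^\top/d-I)X\|^2=\sigma^2n(n+1)+O(\kappa n^2).$$
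Together with (8), this proves the second statement. ∎

**Proposition 6.** W.h.p., $\Lambda([n])=n^{an+o(n)}$, and $\Lambda(S)\le n^{a|S|+o(n)}$ for all $S\subseteq[n]$.

*Proof.* Let $I_k$ be the mutual information between a Haar $Q$ and $k$ matched pairs. Then
$$D(k):=\mathbb E\log\Lambda([k])=kd\gamma/2-I_k .$$

*Regime (L).* We have $\log K(x_i,y_i)=d\gamma/2+(\|y_i\|^2-\|z_i\|^2)/2$. The last term has mean zero and variance $\rho^2d=O(\log n)$. Summing its absolute values over $i$ shows that w.h.p. $K_I(S)=n^{a|S|+o(n)}$ for all $S$.

Also $\mathbb E[\Lambda(S)/K_I(S)]=1$. By Markov's inequality and a union bound, w.h.p. $\Lambda(S)\le e^nK_I(S)$ for all $S$.

For the lower bound, $\log(K_I([n])/\Lambda([n]))$ has mean $I_n$, and its negative part has mean at most $1$. The Gaussian maximum entropy bound and Jensen's inequality give
$$I_n\le\frac{d^2}2\log\Big(1+\frac{n\lambda}d\Big)\le\frac{d^2}2\big(\gamma+\log(1+s)\big)=\frac{nd\gamma}2\Big(\frac dn+\frac{\log(1+s)}s\Big).$$
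Here we used $\lambda\le\gamma(1+\lambda)$. So $I_n=o(n\log n)$, and Markov's inequality completes this case.

*Regimes (C) and (H).* Let $J(t)=\mathbb E\|\nabla_Y\log\Lambda\|^2$ for $n$ rows at correlation $\sqrt t\,\rho$. De Bruijn's identity for the Ornstein–Uhlenbeck flow gives $D(n)=\int_0^1J(t)\,dt/(2t)$. By Lemma 5, $J(t)\le Ct^2\rho^4n^2$.

In (H), Lemma 5 gives $J(t)/(\rho^4n^2)\to t^2$. In (C), the term $\lambda Y$ in (5) is negligible and $\|X^\top X/n-I\|_{\rm op}\to0$. Lemma 4, applied at correlation $\sqrt t\rho$, then gives $J(t)/(\rho^4n^2)\to t\,q(ts_0)/s_0$. Uniform integrability follows from $\|X\bar U\|\le\|X\|$.

In both regimes, dominated convergence gives
$$D(n)\sim\rho^4n^2\,\frac{\bar q(s)}{2s}\sim an\log n .$$
The pairs are i.i.d. given $Q$, so $I_k$ is concave in $k$. Hence $D(k)\le(k/n)D(n)$.

By symmetry, Lemma 5 also bounds $\nabla_X\log\Lambda$. Apply (T1) in the variables $(X,Z)$ with $p=n$. It shows that
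$$|\log\Lambda(S)-D(|S|)|\le C\rho^2n^{3/2}=O(n\sqrt{\log n})$$
with probability at least $1-e^{-n}$. A union bound over the $2^n$ sets finishes the proof. ∎

## 5. The likelihood of wrongly matched rows

**Proposition 7.** W.h.p., for every $S\subseteq[n]$,
$$\sum_{\pi:\ \operatorname{Fix}(\pi)=S}\Lambda_\pi\le n^{n-|S|+o(n)}\,(\Lambda(S)+1).$$

*Proof.* Put $T=[n]\setminus S$. The sum equals $\mathbb E_U[K_U(S)\mathcal Z_T(U)]$, where
$$\mathcal Z_T(U)=\sum_{\pi\text{ a derangement of }T}\ \prod_{i\in T}K(U^\top x_i,y_{\pi(i)}).$$

*Case $d\le n^{1/4}$.* Fix $U$, and let $W$ be the product of the factors along one cycle of length $\ell\ge2$. If one factor is omitted, the rest form a path. Their product has mean $1$, as we see by integrating out the pairs $(x_i,y_i)$ from the end of the path.

Now $W^{1-1/\ell}$ is the geometric mean of these $\ell$ path products. The AM–GM and Jensen inequalities give
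$$\mathbb EW^\beta\le1\qquad(0<\beta\le1-1/\ell).\tag{10}$$

Fix an integer $\ell_0\ge3$. Say that a cycle of length $\ell$ has class $\min(\ell,\ell_0)$. For $V\subseteq[n]$, let $\mathcal Z_V^{(\ell)}$ be the analogous sum over permutations of $V$ whose cycles all have class $\ell$.

If $\ell<\ell_0$, this sum has at most $n^{(1-1/\ell)|V|}$ terms, since each cycle can be started at the least unused point. If $\ell=\ell_0$, it has at most $n^{|V|}$ terms. Distinct cycles are independent. By (10) and subadditivity of $x\mapsto x^{1-1/\ell}$, the mean of $(\mathcal Z_V^{(\ell)})^{1-1/\ell}$ is at most the number of terms. So with probability at least $1-e^{-2n}$,
$$\mathcal Z_V^{(\ell)}(U)\le e^{4n}n^{|V|+n/(\ell_0-1)}.$$

Take a union bound over $V$, over $\ell$, and over $U$ in an operator-norm net of mesh $1/(2\theta nd)$. Since $\theta\le e^\gamma=n^{O(1)}$, the net has size $n^{O(d^2)}=e^{o(n)}$. W.h.p. $\|X\|\|Y\|\le2nd$, and then moving $U$ to the net changes each product by a factor of at most $e$.

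Summing over the partitions of $T$ into classes, we get w.h.p., for all $T$ and $U$,
$$\mathcal Z_T(U)\le e\,\ell_0^ne^{4\ell_0n}\,n^{|T|+n/(\ell_0-1)}.$$
Since $\ell_0$ is arbitrary, the claim follows.

*Case $d>n^{1/4}$.* Now $\rho\to0$. Let $\pi$ be a permutation of a set of rows, with matrix $\Pi$. A Gaussian integral gives
$$\mathbb E\prod_iK(U^\top x_i,y_{\pi(i)})=\det(I-\rho^2\,\Pi\otimes U)^{-1}=\exp\sum_{j\ge1}\frac{\rho^{2j}}j\operatorname{tr}\Pi^j\operatorname{tr}U^j.\tag{11}$$
To check the first equality, put $\Omega=\Pi\otimes U$. The precision matrix has diagonal blocks $(1+2\lambda)I$ and off-diagonal block $-\theta(I+\Omega)$. Moreover,
$$(1+2\lambda)^2I-\theta^2(I+\Omega)(I+\Omega)^\top=\sigma^{-4}(I-\rho^2\Omega)(I-\rho^2\Omega)^\top.$$

Let $v(U)=\sum_{j\ge1}2^{-j}|\operatorname{tr}U^j|/j$, so that $v\le d$. For large $n$, the exponent in (11) is at most $2n\rho^2v(U)$. For a derangement the term $j=1$ vanishes, and the exponent is at most $4n\rho^4v(U)$.

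In (L), let $\mathcal G=\mathbb O_d$, and note that $\rho^4d=O(\log^2n/d)\to0$. In (C) and (H), let $\mathcal G=\{v\le n^{2/3}\}$. In all regimes, $\mathbb E\mathcal Z_T(U)\le n^{|T|}e^{o(n)}$ on $\mathcal G$. Apply Markov's inequality conditionally on the rows in $S$, and take a union bound. W.h.p., for all $S$,
$$\mathbb E_U[\mathbf 1_{\mathcal G}K_U(S)\mathcal Z_T(U)]\le e^{2n}n^{|T|}\Lambda(S).$$

It remains to treat $\mathcal G^c$ in (C) and (H). By (T3) and $|\operatorname{tr}U^j|\le d$, we have $\mathbb E_U|\operatorname{tr}U^j|\le4j$ for all $j$. Hence $\mathbb E_Uv\le4$. Also $v$ is $\sqrt d$-Lipschitz, so (T2) gives $\mathbb P(v>t)\le Ce^{-ct^2}$.

Since $n\rho^2=o(n^{2/3})$, the expected contribution of $\mathcal G^c$ to $\sum_\pi\Lambda_\pi$ is at most
$$n!\,\mathbb E_U[\mathbf 1_{\{v>n^{2/3}\}}e^{2n\rho^2v}]\le n!\,e^{-c'n^{4/3}}\to0 .$$
So this contribution is at most $1$ w.h.p. ∎

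## 6. Proofs of Theorem 2 and Theorem 1(b)

By Propositions 6 and 7, w.h.p., for all $0\le f\le n$,
$$\sum_{\pi:\ |\operatorname{Fix}(\pi)|=f}\Lambda_\pi\le n^{n-f+af+o(n)}.\tag{12}$$

*Proof of Theorem 2.* Since $\Lambda(X,YQ)=\Lambda(X,Y)$, the value $\Lambda_{\pi^*}$ and the $L$ artificial values are i.i.d. The truth is missed only if its value is strictly the smallest. This has probability at most $1/(L+1)$.

By Proposition 6, $\tau=n^{an+o(n)}$ w.h.p. By (12), at most $n^{(1-a)(n-f)+o(n)}$ candidates have $f$ fixed points. This proves (a) and (b).

For (c), let $\mathbb E_0$ denote expectation for independent Gaussian $X,Y$. For any $m,t>0$,
$$\mathbb P(\pi^*\in\mathcal D,\ |\mathcal D|\le m,\ \Lambda_{\pi^*}\le t)=\frac1{n!}\,\mathbb E_0\sum_{\pi\in\mathcal D}\Lambda_\pi\mathbf 1_{\{|\mathcal D|\le m,\ \Lambda_\pi\le t\}}\le\frac{mt}{n!}.$$
Take $m=n^{(1-a-\varepsilon)n}$ and $t=n^{(a+\varepsilon/2)n}$, and apply Proposition 6. ∎

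*Proof of Theorem 1(b).* If $a>1$, let $L\to\infty$ slowly and output any candidate.

Now let $a<1$. The density of the data is $\sum_\pi\Lambda_\pi/n!$, and it is below $1/n$ with probability at most $1/n$. Fix $\delta>0$. By (12), the posterior mass of permutations with overlap at least $\delta$ is w.h.p. at most $n^{-(1-a)\delta n+o(n)}$.

Let $p_{ij}=\mathbb P(\pi^*(i)=j\mid X,Y)$. The expected overlap of a posterior draw is $n^{-1}\mathbb E\sum_{ij}p_{ij}^2$, which therefore tends to $0$. By Cauchy–Schwarz, any estimator $\hat\pi$ has expected overlap
$$\frac1n\mathbb E\sum_ip_{i\hat\pi(i)}\le\Big(\frac1n\mathbb E\sum_{ij}p_{ij}^2\Big)^{1/2}\to0.\qquad∎$$

## 7. Exact recovery when $b>1$

Since $a\ge b>1$, Theorem 2(b) applies. Let $L\to\infty$ slowly. There is $\delta_n\to0$ such that w.h.p. $\pi^*\in\mathcal C$ and every candidate differs from $\pi^*$ on at most $\delta_nn$ rows.

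Let $\pi\ne\pi'$ agree exactly on $S$. Estimate $Q$ by the matrix $\Gamma_S$ defined as follows:

- in (L), the orthogonal matrix nearest to $\rho^{-1}X_S^+Y_S^\pi$, where $X_S^+$ is the pseudoinverse;
- in (C), $\bar U(\theta X_S^\top Y_S^\pi)$;
- in (H), $\rho X_S^\top Y_S^\pi/d$.

Say that $\pi$ *beats* $\pi'$ if
$$\sum_{i\notin S}x_i^\top\Gamma_S\,(y_{\pi(i)}-y_{\pi'(i)})>0 .$$
This relation is antisymmetric and invariant under $Y\mapsto YQ$. Output the candidate that beats all other candidates, if there is one. By the next lemma, this is $\pi^*$ w.h.p. Maximum likelihood does at least as well.

**Lemma 8.** W.h.p., the identity beats every other permutation that moves at most $\delta_nn$ points.

*Proof.* The number of sets $S$ with $|S|\ge(1-\delta_n)n$ is at most $e^{h_nn}$, for some $h_n\to0$ with $h_nn\to\infty$. In each regime we give a condition on $\Gamma_S$ that holds w.h.p. for all these sets.

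Let $\pi$ have fixed set $S$ and move $k$ points. Let $\Pi$ be its matrix on $T=S^c$. The rows in $T$ are independent of $\Gamma_S$. We show that, given any $\Gamma_S$ satisfying the condition, the identity fails to beat $\pi$ with probability at most $n^{-b'k}$, for a constant $b'>1$. This suffices, because at most $n^k$ permutations move $k$ points.

*Regimes (C) and (H).* The condition is
$$\operatorname{tr}\Gamma_S\ge(1-o(1))\,dq(s),\qquad\|\Gamma_S\|^2\le(1+o(1))\,dq(s),\qquad\rho\|\Gamma_S\|_{\rm op}=o(1).\tag{13}$$
In (C), it follows from Lemma 4, a union bound, and $\|\bar U\|_{\rm op}\le1$.

In (H), we have $dq(s)\sim\rho^2n$. The first bound follows from $\mathbb E\sum_i|\langle x_i,y_i\rangle-\rho d|\le n\sqrt{2d}=o(n\rho d)$. The second follows from (7) with $t=2\sqrt n$, a union bound over $S$, and $\rho\|X\|_{\rm op}\|X\|=o(d\sqrt n)$. The third holds because $\rho^2\|X\|_{\rm op}\|Y\|_{\rm op}/d=O(\kappa)$ w.h.p.

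Apply Chernoff's bound and (2) with $H=-\frac\rho2(I-\Pi)\otimes\Gamma_S$. We have $\operatorname{tr}(I-\Pi)=k$ and $\|I-\Pi\|^2=2k$. So the logarithm of the failure probability is at most
$$-\tfrac12\rho^2k\operatorname{tr}\Gamma_S+(\tfrac14+o(1))\rho^2k\|\Gamma_S\|^2\le-(b-o(1))\,k\log n .$$

*Regime (L).* We have $\rho^{-1}X_S^+Y_S-I=\lambda^{-1/2}X_S^+Z_S$. W.h.p., $X_S^\top X_S\succeq(n/2)I$ for all our sets. Given such an $X_S$, the quantity $\|X_S^+Z_S\|^2$ is at most $2/n$ times a $\chi^2_{d^2}$ variable. A union bound gives $\lambda\|\Gamma_S-I\|^2\le C(d^2/n+h_n)$ for all our sets. This implies the condition we use:
$$\lambda\|\Gamma_S-I\|^2=o(\log n),\qquad\lambda\|\Gamma_S-I\|_{\rm op}^2=o(1).\tag{14}$$
For the second bound when $d>n^{1/4}$, use $\lambda\to0$ and $\|\Gamma_S-I\|_{\rm op}\le2$.

Let $\mathbb P'$ be the law of the rows in $T$ when they are regenerated with $\Gamma_S$ in place of $Q$. The eigenvalues $e_j$ of $(I-\Pi)^\top(I-\Pi)$ lie in $[0,4]$ and sum to $2k$. Conditioning on $X_T$ and using the Gaussian tail bound gives
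$$\mathbb P'(\text{failure})\le\mathbb Ee^{-\lambda\|(I-\Pi)X_T\|^2/8}=\prod_j(1+\lambda e_j/4)^{-d/2}\le(1+\lambda)^{-dk/4}=n^{-(b+o(1))k}.$$
The last inequality uses $1+t\lambda\ge(1+\lambda)^t$ for $t\in[0,1]$.

For fixed $\alpha>1$, (14) gives
$$\mathbb E'\Big(\frac{d\mathbb P}{d\mathbb P'}\Big)^\alpha=\mathbb E\exp\Big\{\frac{\alpha(\alpha-1)}2\lambda\|X_T(\Gamma_S-I)\|^2\Big\}=n^{o(k)}.$$
By Hölder's inequality, $\mathbb P(\text{failure})\le n^{-(b(1-1/\alpha)-o(1))k}$. Choose $\alpha$ with $b(1-1/\alpha)>1$. ∎

## 8. Exact recovery fails when $b<1$

In (H) we have $a=b<1$, so Theorem 1(b) applies. In the other two regimes we show that w.h.p. some transposition has larger likelihood than the truth.

We use the second moment method. Let $E_{ij}$, $i<j\le m$, be events given by one symmetric function of the $i$th and $j$th of $m$ i.i.d. variables. By Chebyshev's inequality, one of them occurs w.h.p. if
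$$m^2\,\mathbb P(E_{12})\to\infty\qquad\text{and}\qquad\mathbb P(E_{12}\cap E_{13})=o\big(m\,\mathbb P(E_{12})^2\big).\tag{15}$$

### Regime (L)

Reveal $Q=I$, which can only help. The argument is then that of [DCK, KN, WWXY], and we include it to cover all $d$ at once. Swapping $i$ and $j$ increases the likelihood on the event $E_{ij}=\{\langle x_i-x_j,y_i-y_j\rangle<0\}$.

Let $\Phi$ be the normal distribution function. The bound $\Phi(-t)\ge ce^{-t^2/2}/(1+t)$, a change of variance and Jensen's inequality give
$$\mathbb P(E_{12})=\mathbb E\,\Phi(-\sqrt\lambda\|x_1\|)\ge\frac{c\,(1+\lambda)^{-d/2}}{1+\rho\sqrt d}=n^{-2b-o(1)}.$$

On $E_{12}\cap E_{13}$ we have $\langle X_{[3]},\mathcal LY_{[3]}\rangle<0$, where $\mathcal L$ is the Laplacian of a path on three vertices. Its eigenvalues are $0,1,3$. Chernoff's bound with parameter $\theta/2$ gives
$$\mathbb P(E_{12}\cap E_{13})\le\prod_{t\in\{1,3\}}\big(1+\lambda(t-t^2/4)\big)^{-d/2}=(1+3\lambda/4)^{-d}\le n^{-3b+o(1)}.$$
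Since $b<1$, (15) holds with $m=n$.

### Regime (C)

Here revealing $Q$ would lose a constant factor, so we work with $\Lambda$ itself. Let $m=\lfloor n/\log n\rfloor$, and let $\Gamma$ be the posterior mean of $Q$ given the last $n-m$ pairs. For $i,j\le m$ put $S_{ij}=\theta x_i^\top\Gamma y_j$.

**Lemma 9.** W.h.p., uniformly in $i<j\le m$,
$$\log(\Lambda_{(ij)}/\Lambda_{\rm id})=S_{ij}+S_{ji}-S_{ii}-S_{jj}+o(\log n).$$

*Proof.* Fix $i,j$, and let $M=\theta\sum_{l\ne i,j}x_ly_l^\top$. Let $w=(x_i,x_j,y_i,y_j)$, and let $w'$ be $w$ with $y_i$ and $y_j$ exchanged. Put
$$\Delta(w)=\theta(x_iy_i^\top+x_jy_j^\top),\qquad f(w)=F(M+\Delta(w))-\langle\Gamma,\Delta(w)\rangle .$$
The error term in the lemma is $f(w')-f(w)$. It suffices to show that, for each $\varepsilon>0$, the event $|f(w')-f(w)|>\varepsilon\log n$ has probability smaller than every power of $n$.

Let $\mathbb P_0$ be the law under which $w$ is replaced by artificial standard Gaussian noise, independent of the other rows. Then $\mathbb E_0(d\mathbb P/d\mathbb P_0)^2=e^{2d\gamma}=n^{O(1)}$. By Cauchy–Schwarz, it suffices to work under $\mathbb P_0$. Under this law, $f(w)$ and $f(w')$ have the same conditional mean given the other rows.

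We now bound the gradient of $f$. We have
$$\|\nabla_{y_i}f\|^2=\theta^2\iint x_i^\top(U-\Gamma)(U'-\Gamma)^\top x_i\ \mu_{M+\Delta}(dU)\,\mu_{M+\Delta}(dU').\tag{16}$$

Fix $\eta>0$, and first draw $U,U'$ from $\mu_M$ instead. The matrix $\Gamma$ is a function of the other rows, so $\langle U,\Gamma\rangle$ has the law of $\langle Q,\Gamma\rangle$. By Lemma 4 with $k=n-2$ and $k=n-m$, we have $|\langle U-\Gamma,U'-\Gamma\rangle|\le\eta d$ with probability at least $1-e^{-cn}$.

The vector $x_i$ is independent of $(U-\Gamma)(U'-\Gamma)^\top$, whose operator norm is at most $4$. By the Hanson–Wright inequality, the integrand in (16) exceeds $2\eta d$ with probability at most $e^{-cd}$, where $c=c(\eta)>0$.

By Markov's inequality, after decreasing $c$, both of the following hold outside an event of probability $e^{-cd}$:

- $\|w\|^2\le8d$;
- the set of $(U,U')$ on which the integrand exceeds $2\eta d$ has $\mu_M^{\otimes2}$-measure at most $e^{-cd}$.

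In that case $d\mu_{M+\Delta}/d\mu_M\le e^{\theta\|w\|^2}=e^{o(d)}$. So (16) is at most $3\eta\theta^2d$ for large $n$. The other three blocks of $\nabla f$ are bounded in the same way, and $\|\nabla f\|\le2\theta\|w\|$ always holds.

Take $p=\log n$. Since $\theta^2d=O(\log n)$ and $d\gg p$, we get $\|\nabla f\|_{L^p}\le C\sqrt{\eta\log n}$, with $C$ independent of $\eta$. Applying (T1) conditionally on the other rows gives $\|f(w')-f(w)\|_{L^p}\le C\sqrt\eta\log n$. Hence
$$\mathbb P_0\big(|f(w')-f(w)|>\varepsilon\log n\big)\le(C\sqrt\eta/\varepsilon)^{\log n}.$$
Since $\eta$ is arbitrary, the lemma follows. ∎

Condition on the last $n-m$ pairs. By Lemma 4, we may assume that $\operatorname{tr}\Gamma$ and $\|\Gamma\|^2$ both equal $(1+o(1))q(s_0)d$. Put $v=4b\log n\sim\rho^2dq(s_0)$. For each fixed $3\times3$ matrix $T$, (2) gives
$$\frac1v\log\mathbb E\exp\sum_{i,j\le3}T_{ij}S_{ij}\to\operatorname{tr}T+\tfrac12\|T\|^2 .$$
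By the Gärtner–Ellis theorem, $(S_{ij}/v)_{i,j\le3}$ satisfies a large deviation principle with speed $v$ and rate function $W\mapsto\frac12\|W-I\|^2$.

Choose $\eta>0$ with $b'=b(1+2\eta)^2<1$, and let
$$E_{ij}=\big\{S_{ii},S_{jj}<(\tfrac12-\eta)v,\quad S_{ij},S_{ji}>(\tfrac12+\eta)v\big\}.$$
Each constraint contributes $(b'/2)\log n$ to the exponent. The event $E_{12}$ has four constraints and $E_{12}\cap E_{13}$ has seven. Therefore
$$\mathbb P(E_{12})=n^{-2b'+o(1)},\qquad\mathbb P(E_{12}\cap E_{13})=n^{-7b'/2+o(1)}.$$
So (15) holds, and some $E_{ij}$ occurs w.h.p. For that pair, Lemma 9 gives
$$\log(\Lambda_{(ij)}/\Lambda_{\rm id})\ge4\eta v-o(\log n)>0 .$$
Maximum likelihood thus fails w.h.p., and hence so does every estimator. This completes the proof of Theorem 1. ∎
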